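\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}\def\A{\mathbb{A}}
\def\Qb{\overline{\mathbb{Q}}}\def\db{\bar\partial}
\def\frp{\mathfrak{p}}\def\frl{\mathfrak{l}}\def\frH{\mathfrak{H}}
\def\cA{\mathcal{A}}\def\cC{\mathcal{C}}\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}\def\cS{\mathcal{S}}\def\cX{\mathcal{X}}\def\cM{\mathcal{M}}
\def\ve{\varepsilon}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Rep}{Rep}
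\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\OO}{O}\DeclareMathOperator{\GSO}{GSO}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\Mp}{Mp}\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\UU}{U}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Nrd}{Nrd}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Plectic regulators over real quadratic fields]{Plectic regulators and $L(E,2)$ for elliptic curves over real quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $E$ be an elliptic curve over a real quadratic field, with a prime of non-split multiplicative reduction and with $L(E,1)\neq0$. We prove Beilinson's regulator formula for $L(E,2)$, up to an algebraic factor, for extensions of Nori motives. More precisely, we construct two extensions of $\Q(0)$ by $H^1(E)(2)$ whose exterior product, viewed in the second extension group of mixed plectic Hodge structures, is given by a nonzero algebraic multiple of $L''(E,0)$.
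\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a totally real field of degree $g$. Nekov\'a\v r and Scholl \cite{NS} proposed that non-critical $L$-values over $F$ should be read in the $g$-th extension group of a category of \emph{plectic} objects. The Hodge theoretic version of this category was made explicit by Bannai, Hagihara, Kobayashi, Yamada, Yamamoto and Yasuda \cite{B1}. They proved that $\Ext^g$ of an exterior product of $g$ mixed Hodge structures is the tensor product of the $g$ groups $\Ext^1$. The arithmetic question behind this formalism is whether the class defined by an $L$-value is the exterior product of $g$ extensions which come from algebraic varieties over $F$. This is the regulator formula of Beilinson's conjecture over $F$; see \cite{B2} for the conjectural picture in the case of Hecke characters. In this article we answer the question, up to an algebraic factor, for a class of elliptic curves when $g=2$.

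From now on $F$ is real quadratic, with embeddings $\sigma_1,\sigma_2$. For nonzero complex numbers we write $a\sim b$ if $a/b$ is algebraic. For an elliptic curve $E$ over $F$, let $H^1_\cM$ be the group of extensions of $\Q(0)$ by $H^1(E)(2)$ in the category of Nori motives over $F$. Two elements $u_1,u_2\in H^1_\cM$ have a regulator determinant $R(u_1,u_2)\in\R$, which is recalled in \S\ref{ss:reg}.

\begin{theorem}[=Theorem \ref{thm:main}]\label{thm:intro}
Suppose that $E$ has non-split multiplicative reduction at some prime and that $L(E,1)\ne0$. Then there exist $u_1,u_2\in H^1_\cM$ such that
\[
 R(u_1,u_2)\sim L''(E,0)\sim\pi^{-4}L(E,2).
\]
\end{theorem}

Every elliptic curve over $F$ with non-integral $j$-invariant has infinitely many quadratic twists satisfying these hypotheses.

Formulas of this kind were proved by Bloch \cite{Bl} and Deninger \cite{De} in cases with complex multiplication, and by Beilinson \cite{Be} for modular curves. The latter result covers elliptic curves over $\Q$, and was applied by Brunault \cite{Bru} to modular abelian varieties and certain $\Q$-curves. These proofs start from elliptic or modular units. A general curve over $F$ is not a factor of a modular Jacobian, and Shimura curves over $F$ have no cusps. As far as we know, the formula had not been proved for any curve over $F$ without complex multiplication which is not a $\Q$-curve. See \cite{ABH} for recent, partly numerical, work on a rank two case of Beilinson's conjecture.

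Theorem \ref{thm:intro} is weaker than the conjecture in the following respects. The factor is shown to be algebraic rather than rational. We do not show that the $u_i$ come from $K_2(E)$, or that they are unramified at the split multiplicative primes. We also prove no upper bound for the rank of $H^1_\cM$.

We now describe the individual sections. In \S2 we define the regulator and compare the periods of $E$ with central $L$-values. In \S3 we construct theta series with values in differential forms on a Hilbert--Siegel variety $X$ of genus two over $F$. In \S4 we attach to $E$ two Saito--Kurokawa classes $\theta^1,\theta^2\in H^2(X,\omega^2)$, one for each real place. They span a plane defined over $\Qb$, and we let $D$ be the Petersson covolume of a $\Qb$-basis of this plane. The main result of \S5 is that the coordinates of $\theta^1$ and $\theta^2$ are regulators.

\begin{theorem}[=Theorem \ref{thm:ext}]
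For every $\Q$-rational linear form $\lambda$ on $H^2(X,\omega^2)$ there exists $u\in H^1_\cM$ whose regulator at $\sigma_j$, paired with an invariant differential of $E$, is a fixed nonzero algebraic multiple of $\lambda(\theta^j)$ for $j=1,2$.
\end{theorem}

In \S6 we prove that the theta kernel of the dual pair $\Mp_4\times\OO(3,2)$ yields an algebraic class in coherent cohomology. This class pairs $\theta^1$ with $\theta^2$, and therefore determines $D$.

\begin{theorem}[=Theorem \ref{thm:period}]
For a suitable totally odd quadratic character $\ve$, we have $D^2\sim\pi^{-18}L(E,1)L(E\otimes\ve,1)$.
\end{theorem}

The norms of $\theta^1$ and $\theta^2$ involve $L(E,2)$ by the Rallis inner product formula, and Theorem \ref{thm:intro} follows.

The expectation that periods of higher coherent cohomology in singular weight are regulators comes from the conjectures of Prasanna--Venkatesh \cite{PV}, Horawa \cite{Ho}, Oh \cite{Oh} and Horawa--Prasanna \cite{HP}. The use of Petersson covolumes is taken from \cite{PV} and \cite{Oh}. Our differential forms extend those of Kudla--Millson \cite{KM} and Funke--Millson \cite{FM}. Related transgressions appear in \cite{GaS}, and our parameter $t$ is modelled on the twistor line of \cite{Go}. The enlargement of quadratic spaces in \S\ref{ss:division} is a derived form of the embedding trick of Borcherds \cite{Bo}. Among the results that we quote, \cite{BMM} relies on Arthur's endoscopic classification.

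\section{Regulators and periods of elliptic curves}

In this section we fix notation and prove a period relation which will be needed at the very end. We let $E$ be as in Theorem \ref{thm:intro}, with non-split multiplicative reduction at $\frp$. For $j\in\{1,2\}$ we put $j'=3-j$ and $E_j=(E\otimes_{\sigma_j}\C)(\C)$. We fix a nonzero invariant differential $\eta$ over $F$. Its real and imaginary periods on $E_j$ are denoted by $\Omega_j^+$ and $\Omega_j^-$, and we put $\Omega^\pm=\Omega_1^\pm\Omega_2^\pm$. All $L$-functions are without archimedean factors unless we say otherwise. We write $\A$ for the adeles of $F$, and we give $[G]=G(F)\backslash G(\A)$ its probability measure.

\subsection{The plectic regulator}\label{ss:reg}

We use Nori motives with rational coefficients \cite{HM}. Let $u\in H^1_\cM$. Its Hodge realization at $\sigma_j$ is an extension of $\R(0)$ by $H_j=H^1(E_j,\R(2))$. Since $F^0$ and $\overline F^0$ vanish on $H_j\otimes\C$, the element $1$ has unique lifts $u_F\in F^0$ and $u_{\overline F}\in\overline F^0$. The class of the extension is
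\[
 r_j(u)=\tfrac12(u_F-u_{\overline F})\in H^1(E_j,i\R)\cong\Ext^1_{\mathrm{MHS}_\R}(\R(0),H_j).
\]
As $\sigma_j$ is real, $r_j(u)$ is a real multiple of $b_j$, where $b_j$ is $2\pi i$ times a generator of $H^1(E_j,\Q)^-$. Note that
\begin{equation}\label{eq:b}
 \int_{E_j}b_j\wedge\eta\sim\pi\Omega_j^+.
\end{equation}
Let $\cG$ be the tannakian fundamental group of $\mathrm{MHS}_\R$. By the last corollary of \cite[\S5]{B1}, the tensor product of the two groups above is $\Ext^2_{\Rep_\R(\cG^2)}(\R(0),H_1\boxtimes H_2)$.

\begin{definition}
The \emph{plectic regulator} of $u_1\wedge u_2\in\bigwedge^2H^1_\cM$ is the element
\[
 r_1(u_1)\otimes r_2(u_2)-r_1(u_2)\otimes r_2(u_1)=R(u_1,u_2)\,b_1\otimes b_2
\]
of $\Ext^2_{\Rep_\R(\cG^2)}(\R(0),H_1\boxtimes H_2)$.
\end{definition}

\subsection{Shimura curves and quadratic twists}

By \cite{FLS}, the curve $E$ corresponds to a cuspidal representation $\rho$ of $\PGL_2(\A)$. Let $B^j$ be the quaternion algebra ramified exactly at $\frp$ and $\sigma_{j'}$, and let $\rho^j$ be the transfer of $\rho$ to $(B^j)^\times/F^\times$. We identify the finite adeles of $B^1$ and $B^2$. The component $\rho^j_\frp$ is the unramified quadratic character of the reduced norm. In particular, \emph{no finite component of $\rho^j$ is trivial}.

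There is a tower of Shimura curves $C$ over $F$ which is uniformized by $B^j$ at $\sigma_j$. The morphisms $x\colon C\to E$, modulo locally constant ones, span a $\Q$-form $\rho_\Q$ of the finite part of $\rho^j$ (see \cite[Chapter 3]{YZZ}). Let $f_x\in\rho^j$ be the function corresponding to $x^*\eta$ at $\sigma_j$. Since the hyperbolic area of $C$ lies in $\pi\Q$, we have for $x\neq0$
\begin{equation}\label{eq:fx}
 \|f_x\|^2\sim\pi^{-1}\Omega_j^+\Omega_j^-.
\end{equation}
Relations like (3) below are studied systematically, by the same method, in \cite{GM}.

\begin{lemma}\label{lem:twist}
\begin{enumerate}
\item There exists a totally positive $d\in F$ such that the character $\ve$ of $F(\sqrt{-d})$ is ramified at $\frp$, is trivial at the other bad primes of $E$, and satisfies $L(E\otimes\ve,1)\ne0$.
\item Each $B^j$ contains a quadratic field $F'$ such that the period over $F'^\times\A^\times\backslash\A_{F'}^\times$ is not identically zero on $\rho^j$.
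\item We have $L(E,1)/L(E\otimes\ve,1)\sim\Omega^+/\Omega^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be a quadratic character which is trivial at the bad primes other than $\frp$. The root number of $E\otimes\chi$ is $\chi_\infty(-1)$ if $\chi_\frp$ is trivial or ramified, and is $-\chi_\infty(-1)$ otherwise. When it is $+1$, the theorem of Friedberg and Hoffstein \cite{FH} gives infinitely many quadratic characters with the same components at the bad and infinite places and with nonzero central value. This proves (1).

Take $j=1$. Let $\chi^+=1$, and let $\chi^-$ be totally odd and trivial at all bad primes, with $L(E\otimes\chi^-,1)\neq0$. For $\chi=\chi^\pm$, choose a quadratic extension $F'$ which is inert at $\frp$ and split at the other bad primes, and whose character $\chi'$ has signature $(+,-)$ and satisfies $L(E\otimes\chi\chi',1)\ne0$. Then $F'$ embeds in $B^1$, and every $\rho^1_v$ has a nonzero linear form transforming by $\chi\circ N_{F'/F}$. At $\sigma_1$ the local toric integral of the lowest weight vector is positive and is independent of $\chi$.

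Let $\gamma^\pm$ be the sum of the closed geodesics on $C$ in an adelic orbit of $F'^\times$, weighted by $\chi\circ N_{F'/F}$. The integral of $x^*\eta$ over $\gamma^\pm$ is the toric period of $f_x$ times the total length. By the class number formula, the square of the length cancels the factor $L(1,\chi')^{-2}$ in Waldspurger's formula \cite[Theorem 1.4]{YZZ}. Thus, for suitable $x$,
\[
 \Bigl|\int_{\gamma^\pm}x^*\eta\Bigr|^2\sim c\,L(E\otimes\chi^\pm,1)L(E\otimes\chi^\pm\chi',1),
\]
where $c$ is independent of the sign and of $F'$. This gives (2).

Complex conjugation acts on $C$ by $z\mapsto\bar z$ on $\C\smallsetminus\R$ (see \cite{MS}), so it sends $\gamma^\pm$ to $\pm\gamma^\pm$. Hence the left hand side is $\sim(\Omega_1^\pm)^2$. By \cite[Theorem 4.3]{Sh1}, a nonzero twisted central value depends, up to $\sim$, only on the signature of the twist. Denoting the four classes by $c^{\pm\pm}$, we obtain the first of the relations
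\[
 (\Omega_1^+/\Omega_1^-)^2\sim\frac{c^{++}c^{+-}}{c^{--}c^{-+}},\qquad
 (\Omega_2^+/\Omega_2^-)^2\sim\frac{c^{++}c^{-+}}{c^{--}c^{+-}}.
\]
The case $j=2$ is symmetric and gives the second. Their product is the square of (3).
\end{proof}

We fix $d$ and $\ve$ for the rest of the article.

\section{Theta series with values in differential forms}

In this section we construct two cocycles in the Weil representation. We then explain how to recover a class in $H^2(X,\omega^2)$ from holomorphic theta series of larger quadratic spaces.

\subsection{Cocycles in the Fock model}\label{ss:fock}

Consider the dual pair $\Sp_4(\R)\times\OO(n,2)$. Its Fock model is the polynomial ring $\cP$ in the variables $z_{\alpha a}$, $w_a^+$, $w_a^-$, where $1\le\alpha\le n$ and $a=1,2$. The group $\UU(2)$ acts on $z$ by the standard representation and on $w^\pm$ by its dual, with an overall twist by $\det^{(n-2)/2}$. In the Schr\"odinger model, polynomials with algebraic coefficients become the Gaussian times polynomials in $\sqrt\pi\,x$ with algebraic coefficients. Over $F$, we call a Schwartz function \emph{algebraic} if it is a sum of products of such functions at the real places with $\Qb$-valued functions at the finite places.

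Let $\frH$ be the Siegel upper half space of genus two, and let $\mathbb D$ be the space of oriented negative planes. Let $\xi_{ab}=\xi_{ba}$ be the standard $(0,1)$-forms at the base point of $\frH$. Let $e_\alpha^+$ and $e_\alpha^-$ be the standard $(1,0)$- and $(0,1)$-forms at the base point of $\mathbb D$. After rescaling variables and forms by algebraic numbers, the formulas of \cite{KM} for the Weil representation give the following differentials on $\cP$-valued cochains, with summation over repeated indices:
\begin{gather*}
 \db_\frH=\xi_{ab}\Bigl(w_a^+w_b^-+\frac12\frac{\partial^2}{\partial z_{\alpha a}\partial z_{\alpha b}}\Bigr),\\
 \partial_{\mathbb D}=e^+_\alpha\Bigl(z_{\alpha a}w_a^-+\frac{\partial^2}{\partial z_{\alpha a}\partial w_a^+}\Bigr),\qquad
 \db_{\mathbb D}=e^-_\alpha\Bigl(z_{\alpha a}w_a^++\frac{\partial^2}{\partial z_{\alpha a}\partial w_a^-}\Bigr).
\end{gather*}
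Put $Z_a^\pm=z_{\alpha a}e_\alpha^\pm$ and $W_a^\pm=\xi_{ab}w_b^\pm$. For $t\in[0,1]$ and odd auxiliary variables $\zeta_a^\pm$, put
\[
 A=\zeta_a^+(Z_a^++tW_a^+)+\zeta_a^-(Z_a^-+(1-t)W_a^-),\qquad S=\xi_{ab}\zeta_a^+\zeta_b^-.
\]
Let $\cH_k$ be the space of pluriharmonic polynomials $p(z)$ with $p(zg)=\det(g)^kp(z)$. For $n>4$ it is the irreducible representation of $\SO(n)$ with highest weight $(k,k,0,\dots,0)$.

\begin{definition}
We let $\Phi$ be the coefficient of $\zeta_1^+\zeta_2^+\zeta_1^-\zeta_2^-$ in $\exp(A+dt\,S)$. For $p\in\cH_k$, we let $\Psi_k(p)=p(z)(Z_1^-+W_1^-)(Z_2^-+W_2^-)$.
\end{definition}

Let $\cL$ be the tautological line bundle on $\mathbb D$, so that $\Omega^1_{\mathbb D}=\cL\otimes\C^n$ as homogeneous bundles. The cochain $\Phi$ has scalar weight $(n+2)/2$ on $\frH$ and trivial coefficients on $\mathbb D$. The cochain $\Psi_k$ has scalar weight $n/2+k$ and coefficients in $\cH_k^\vee\otimes\cL^2$.

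\begin{lemma}\label{lem:cocycle}
\begin{enumerate}
\item We have $(\db_\frH+d_{\mathbb D}+d_t)\Phi=0$ and $(\db_\frH+\db_{\mathbb D})\Psi_k=0$.
\item On $\mathbb D$, the form $\Phi|_{t=0}$ has holomorphic degree $2$, and $\Phi|_{t=1}$ has antiholomorphic degree $2$.
\item For $n\geq2$, the part of $\Phi$ of degree $0$ on $\frH$ is $c_0(2\pi i)^2\varphi_{\mathrm{KM}}$. Here $\varphi_{\mathrm{KM}}$ is the Kudla--Millson form, and $c_0\in\Qb^\times$ is independent of $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\db_\frH+d_{\mathbb D}=M+M'$, where $M$ is the multiplication operator and $M'$ is the second order part. Put $\kappa=e_\alpha^+e_\alpha^-$. Since $A$ is linear in $z$ and $w$, the three terms of $M'$ multiply $e^A$ by $-\kappa S$, $t\kappa S$ and $(1-t)\kappa S$. Hence $M'e^A=0$. The odd derivation $\iota=w_a^-\partial/\partial\zeta_a^++w_a^+\partial/\partial\zeta_a^-$ satisfies $\iota A=M$ and $\iota S=-\partial A/\partial t$. It follows that
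\[
 (M+M'+d_t-\iota)\exp(A+dt\,S)=0.
\]
The image of $\iota$ has no term of top degree in $\zeta$, so $\Phi$ is closed.

For $\Psi_k$, apply the same argument to $p\,e^A$ with $t=0$ and $\zeta^+=0$. The terms in which both derivatives fall on $p$ vanish by pluriharmonicity. Those in which both fall on $e^A$ vanish because $e_\alpha^-e_\alpha^-=0$. The mixed terms are $(\partial p/\partial z_{\alpha a})(\xi_{ab}\zeta_b^-e_\alpha^-+e_\alpha^-\zeta_b^-\xi_{ab})e^A=0$.

Assertion (2) is clear. The part of degree $0$ is $\pm Z_1^+Z_2^+Z_1^-Z_2^-$, which is the defining expression of $\varphi_{\mathrm{KM}}$ up to a constant. Its value at $x=0$ is an algebraic multiple of $\kappa^2$, whereas $\varphi_{\mathrm{KM}}(0)=c_1(\cL)^2$. This gives (3).
\end{proof}

We will also use the following part of Howe's theory \cite[\S\S3--4]{How}. The \emph{degree} of a $K$-type is the least degree in which it occurs in the Fock model.

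\begin{lemma}[\cite{How}]\label{lem:howe}
Let $\Pi$ and $\Xi$ be corresponding representations of $\OO(p,q)$ and $\Mp_4(\R)$, and let $\varsigma$ be a $K$-type of minimal degree in $\Pi$. Then $\varsigma$ occurs in the joint harmonics, paired with a $K$-type $\varsigma'$, and the quotient map to $\Pi\otimes\Xi$ is injective on this copy of $\varsigma\otimes\varsigma'$. If $\varsigma$ occurs once in $\Pi$, then $\varsigma'$ occurs once in $\Xi$.
\end{lemma}

\subsection{Coherent cohomology}

All Shimura varieties below have neat level. We will use the higher Koecher principle in the following form.

\begin{proposition}[{\cite[\S4.2]{La}; see also \cite{Si}}]\label{prop:koecher}
Let $Y$ be a Shimura variety whose boundary in the minimal compactification has codimension $c$, and let $\cF$ be an automorphic vector bundle. For $i<c-1$, the maps
\[
 H^i(Y^{\mathrm{tor}},\cF^{\mathrm{can}})\to H^i(Y,\cF)\to H^i(Y^{\mathrm{an}},\cF)
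\]
are bijective.
\end{proposition}

In this range the analytic cohomology is finite dimensional. By Serre duality, every linear form on it is therefore integration against a compactly supported $\db$-closed form.

Let $X=\Gamma\backslash\frH^2$, where $\Gamma\subset\Sp_4(F)$ is a principal congruence subgroup, always taken small enough for the forms under consideration. Let $\omega^k$ be the line bundle of modular forms of parallel weight $k$. The variety $X$ has dimension $6$ and its boundary has codimension $4$, so Proposition \ref{prop:koecher} applies to $H^2(X,\omega^2)$. The forms with rational Fourier coefficients span the ring of modular forms \cite[\S10]{Sh2}. They define a model of $(X,\omega)$ over $\Q$, and rationality on $X$ always refers to this model.

\subsection{Division by theta series}\label{ss:division}

Fix a prime $\frl$. Choose a finite set $\Sigma\not\ni\frl$ of primes such that a quadratic character which is unramified outside $\frl\infty$ and trivial at $\Sigma$ is trivial. Let $P$ be a totally positive quadratic space of dimension $16$ over $F$. Let $\mathbb H(c)$ denote the hyperbolic plane over $\mathcal O_v$ scaled by $c$, and let $\varpi_v$ be a uniformizer. We choose a lattice $\Lambda\subset P$ such that $\Lambda_v$ has an orthogonal summand $\mathbb H(1)^2$ for all $v$, and an orthogonal summand $\mathbb H(1)^2\oplus\mathbb H(\varpi_v)^2$ for $v\in\Sigma$.

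Let $p_0$ be either $1$ or the product over the two real places of nonzero elements of $\cH_2$ with algebraic coefficients. For $\varphi\in\cS(P(\A_f)^2)$, the series
\[
 h(\varphi)=\sum_{x\in P^2}\varphi(x)\,p_0(x)\,e^{2\pi i\tr(T(x)\tau)}
\]
is a holomorphic modular form of weight $m=8$ or $m=10$, respectively. Here $T(x)$ is the moment matrix of $x$.

\begin{lemma}\label{lem:basepoint}
There exist $\Q$-valued functions $\varphi_1,\dots,\varphi_N$, equal to the characteristic function of $\Lambda_v^2$ at every $v\ne\frl$, such that the forms $h_a=h(\varphi_a)$ have no common zero on $\frH^2$.
\end{lemma}

\begin{proof}
For fixed $\tau$, the sum over a coset $y+\Lambda^2$ is a continuous function of $y\in(P\otimes_\Q\R)^2/\Lambda^2$. Its Fourier coefficients are the values on a lattice of a nonzero polynomial times a Gaussian, so it is not identically zero. Since $\frl$-power torsion points are dense, some admissible $\varphi$ has $h(\varphi)(\tau)\ne0$. The span of all these series is an increasing union of finite dimensional spaces stable under one fixed congruence subgroup. Their zero loci form a decreasing sequence of algebraic subsets with empty intersection, so one of them is empty.
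\end{proof}

By a \emph{theta family} we mean the following data, indexed by the subsets $I\subset\{1,\dots,N\}$ with $|I|\le3$. We are given manifolds $Y_I$ with compatible maps $Y_I\to Y_J$ for $I\subset J$. We are also given closed forms $\Theta_I$ on $X\times Y_I$, of type $(0,*)$ on $X$ and with values in $\omega^{2+m|I|}$, such that
\begin{equation}\label{eq:family}
 \Theta_{I\cup\{a\}}|_{X\times Y_I}=h_a\,\Theta_I\qquad(a\notin I).
\end{equation}
On $Y_I$ we use either the de Rham complex, or the Dolbeault complex of a compatible system of bundles. We denote this complex by $A(Y_I)$, and we let $A_\bullet$ be the total complex of
\[
 \bigoplus_{|I|=3}A(Y_I)\xrightarrow{\ \delta\ }\bigoplus_{|I|=2}A(Y_I)\xrightarrow{\ \delta\ }\bigoplus_{|I|=1}A(Y_I),
\]
placed in degrees $0,1,2$, where $\delta$ is the alternating sum of restrictions. One further application of $\delta$ gives a map $A_\bullet\to A(Y_\emptyset)[-2]$. Put $M_I=H^0(X,\omega^{2+m|I|})$.

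\begin{proposition}\label{prop:division}
Let $k$ be $\Q$ or $\Qb$, and suppose that the $h_a$ are $k$-rational. Let $\lambda$ be a $k$-rational linear form on $H^2(X,\omega^2)$, represented by a compactly supported form $\beta$. Then there exist compactly supported forms $\beta_I$ on $X$, of type $(6,3+|I|)$ for $1\le|I|\le3$, with the following properties.
\begin{enumerate}
\item For $|I|=3$, the linear form $\mu_I$ on $M_I$ defined by $\beta_I$ is $k$-rational.
\item For every theta family, the forms $\gamma_I=\int_X\beta_I\wedge\Theta_I$ define, up to signs depending on $|I|$, a cocycle of $A_\bullet$. Its image in $A(Y_\emptyset)$ is $\int_X\beta\wedge\Theta_\emptyset$.
\end{enumerate}
\end{proposition}

\begin{proof}
The Koszul complex of $h_1,\dots,h_N$ is an exact complex of vector bundles
\begin{equation}\label{eq:koszul}
 0\to\omega^2\to\bigoplus_{|I|=1}\omega^{2+m}\to\bigoplus_{|I|=2}\omega^{2+2m}\to\cdots.
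\end{equation}
Its transpose, also denoted by $\delta$, is exact on compactly supported forms. Writing $\beta^{(i)}=(\beta_I)_{|I|=i}$, we may therefore solve successively
\[
 \delta\beta^{(1)}=\beta,\qquad\delta\beta^{(2)}=\db\beta^{(1)},\qquad\delta\beta^{(3)}=\db\beta^{(2)}.
\]
Now (2) follows from \eqref{eq:family} and Stokes' theorem.

By Stokes' theorem again, $(\mu_I)$ is a cycle in the dual of the complex $M^\bullet$, where $M^i=\bigoplus_{|I|=i+1}M_I$. Up to sign, its class is the composite of $\lambda$ with the map $H^2(M^\bullet)\to H^2(X,\omega^2)$ given by \eqref{eq:koszul}. This class is $k$-rational, so $(\mu_I)$ differs from a $k$-rational cycle by a boundary. Every linear form on $M^3$ is given by a compactly supported form $\beta^{(4)}$ of top degree. Replacing $\beta^{(3)}$ by $\beta^{(3)}+\delta\beta^{(4)}$ for a suitable $\beta^{(4)}$, we obtain (1).
\end{proof}

\section{Saito--Kurokawa classes}

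In this section we define the classes $\theta^j$ and the period $D$. We use the quadratic spaces
\[
 V^j=(B^j,d\Nrd)=V_3^j\oplus\langle d\rangle,\qquad V_5=\text{the split space of dimension $5$ and determinant $1$},
\]
where $V_3^j$ is the trace zero part. Thus $V^j$ has signature $(2,2)$ at $\sigma_j$ and $(4,0)$ at $\sigma_{j'}$. The space $V_5$ has signature $(3,2)$ at both places, and $\SO(V_5)=\PGSp_4$. Left and right multiplication give two projections $\pr_1,\pr_2\colon\GSO(V^j)\to(B^j)^\times/F^\times$. They are interchanged by the main involution, and they restrict to the same isomorphism on $\SO(V_3^j)$. We write $\theta_V(\varphi,f)$ for the theta lift to genus two of an automorphic form $f$ on $\SO(V)$.

\subsection{Saito--Kurokawa representations}\label{ss:SK}

We recall the following facts from \cite{PS}, \cite{Sc}, \cite{Ga} and \cite{GT1}.
\begin{enumerate}
\item[(a)] For each place $v$ there is a representation $\Pi_v^+$ of $\SO(V_5)(F_v)$, the Langlands quotient of the representation induced from $|\cdot|^{1/2}\otimes\rho_v$. If $\rho_v$ is square integrable, there is also a tempered representation $\Pi_v^-$. Both are theta lifts from $\Mp_2$. They are also the similitude theta lifts of $\rho_v\boxtimes1$ and of its transfer to the division algebra, respectively.
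\item[(b)] A cuspidal representation nearly equivalent to $\bigotimes\Pi_v^+$ occurs with multiplicity one. It has the form $\bigotimes\Pi_v^{\pm}$, where the product of the signs is the root number of $\rho$, which is $+1$.
\item[(c)] At a real place, $\Pi^-$ is the sum of the holomorphic representation with lowest $K$-type $(2,2)$ and its conjugate. The lowest $K$-type of $\Pi^+$ is $(1,-1)$, and it occurs once.
\item[(d)] The representation $\Pi_\frp^-$ is supercuspidal, since $\rho_\frp^j$ is nontrivial.
\end{enumerate}

Let $\Pi^j$ be the global similitude lift of $\rho^j\circ\pr_1$. Its Fourier coefficient at the binary form $F'\subset B^j$ is a transform of the toric period of $\rho^j$, so $\Pi^j\ne0$ by Lemma \ref{lem:twist}(2). The lift to genus one vanishes, because the Satake parameters of $\rho^j\circ\pr_1$ do not contain $1$. Hence $\Pi^j$ is cuspidal. It is irreducible, with sign $-$ exactly at $\frp$ and $\sigma_{j'}$, so its finite part $\Pi_f$ is independent of $j$. By Howe duality for similitudes \cite{GT1}, both lifts factor at the finite places through the same map
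\[
 \vartheta=\textstyle\bigotimes_v\vartheta_v\colon\cS(V^j(\A_f)^2)\otimes\rho_\Q\longrightarrow\Pi_f,
\]
which is unique up to a scalar.

The quadratic twists of $\Pi^j$ have distinct Satake parameters, so they are mutually orthogonal. By Fourier analysis on $\A^\times/F^\times\A^{\times2}$, it follows that \emph{restriction from $[\PGSp_4]$ to $[\Sp_4]$ is an isometry on $\Pi^j$}.

\subsection{Petersson norms of theta lifts}

A \emph{model} of a cuspidal representation is a $\Qb$-form on which the Petersson product is $\Qb$-valued, and which is stable under the finite adelic group and under the archimedean pair $(\mathfrak g,K)$ taken over $\Qb$. By Schur's lemma, two models of an irreducible representation differ by a scalar of algebraic absolute value. We consider the following representations $\cA$ of orthogonal groups in $r$ variables, together with constants $a_r>0$:
\[
\begin{array}{lll}
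 r=3: & \cA\text{ an automorphic extension of }\rho^j\text{ to }\OO(V_3^j), & a_3^2=\pi^{-8}L(E,2),\\[2pt]
 r=4: & \cA=\rho^j\circ\pr_1\text{ on }\SO(V^j), & a_4^2=\pi^{-12}|L(E,2)L(E,1)|,\\[2pt]
 r=5: & \cA=\Pi^j\otimes\ve\text{ on }\SO(V_5), & a_5^2=\pi^{-10}|L(E\otimes\ve,1)|.
\end{array}
\]

\begin{proposition}\label{prop:norm}
Suppose that the lift of $\cA$ to genus two is cuspidal. If $f,f'$ lie in a model of $\cA$ and $\varphi,\varphi'$ are algebraic, then $\langle\theta(\varphi,f),\theta(\varphi',f')\rangle\in a_r^2\,\Qb$. Consequently, the forms $a_r^{-1}\theta(\varphi,f)$ span a model of the lift.
\end{proposition}

\begin{proof}
A lift from $\SO$ is a finite sum of lifts from $\OO$ of vectors in the induced representation, so we may apply the Rallis inner product formula \cite{GQT}, \cite{Ya}. Put $s_0=(5-r)/2$. For factorizable data, the inner product is a rational multiple of the value at $s_0$ of the Euler product of the doubling integrals
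\[
 Z_v(s)=\int\langle h\varphi_v,\varphi_v'\rangle\langle hf_v,f_v'\rangle\Delta_v(h)^{s-s_0}\,dh.
\]
At almost all places $Z_v(s)=L_v(s+\frac12,\cA)/b_v(s)$, where $b(s)=\prod_{i=1}^{[r/2]}\zeta_F(2s+r+1-2i)$. At every place $Z_v(s)/L_v(s+\frac12,\cA)$ is holomorphic at $s_0$. Since $\zeta_F(2)\sim\pi^4$ and $\zeta_F(4)\sim\pi^8$, the Tamagawa measure is, up to an algebraic factor, the product of the following local measures. At finite places, compact open subgroups have rational volume. At real places, the compact inner form has volume one.

At a finite place the normalized integral is a rational function of $q_v^{-s}$ over $\Qb$, so its value at $s_0$ is algebraic. The values $L(s_0+\frac12,\cA)$ in the three cases are
\[
 \sim L(E,2),\qquad\sim L(E,2)L(E,1),\qquad\sim L(E\otimes\ve,1)L(1,\ve)L(0,\ve)\sim\pi^2L(E\otimes\ve,1).
\]
Thus $L(s_0+\frac12,\cA)/b(s_0)\sim a_r^2$. The archimedean $L$-factors are holomorphic at $s_0+\frac12$; for $r=5$ this uses that $\ve$ is odd. It remains to prove that $Z_v(s_0)\in\Qb$ at a real place. This is clear if the group is compact.

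Suppose that the signature is $(n,2)$, with $n=r-2$. Then $\Delta=\prod_i(\cosh t_i)^{-1}$ in Cartan coordinates. A Gaussian integral shows that $\langle h\varphi_v,\varphi_v'\rangle$ is an even power of $\Delta$ times a matrix coefficient of a finite dimensional representation $U$ defined over $\Qb$. We must therefore integrate $\Delta^{s'}$ against an algebraic matrix coefficient of $\cA_v\otimes U$, and evaluate at an even integer $s'$. We may average this matrix coefficient over $K\times K$.

Realize $\cA_v$ over $\Qb$ in a principal series, and let its continuous parameter $\nu$ vary. For generic $\nu$, the tensor product with $U$ is a direct sum of principal series, and the projectors are rational in $\nu$. The spherical summands have parameters $\nu+\mu$, where the weights $\mu$ of $U$ lie in one class $\mu_0$ modulo $2$. The averaged matrix coefficient is thus a combination, with coefficients in $\Qb(\nu)$, of the spherical functions $\phi_{\nu+\mu}$. The spherical doubling integral \cite{PSR} is
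\[
 \frac{\int\Delta^{s'}\phi_\nu\,dh}{\int\Delta^{s'}dh}=\frac{G(s',\nu)}{G(s',\nu_0)},\qquad
 G(s',\nu)=\prod_i\Gamma\Bigl(\frac{s'-\frac n2+\nu_i}2\Bigr)\Gamma\Bigl(\frac{s'-\frac n2-\nu_i}2\Bigr),
\]
where $\nu_0$ is the parameter of the trivial representation. For our measure, $\int\Delta^{s'}dh$ is an algebraic multiple of $\Gamma(s'-n)/\Gamma(s')$. A shift of $\nu$ by even integers changes $G$ by a rational function. Specializing $\nu$ while $\operatorname{Re}s'$ is large, we conclude that $Z_v$ is an element of $\Qb(s')$ times $G(s',\nu+\mu_0)/G(s',\nu_0)$.

If $r$ is odd, all coordinates of $\nu$ and $\nu_0$ lie in $\frac12+\Z$. At an even integer $s'$, each pair of Gamma factors then has one integral and one half-integral argument. If $r=4$, then $\cA_v$ is a subquotient of the principal series containing the trivial representation, so we may take $\nu=\nu_0$ and $\mu_0=0$. In both cases the leading coefficient of the ratio is algebraic, as required.

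For the last assertion, note that the Gram matrix of any finite set of the forms $a_r^{-1}\theta(\varphi,f)$ is algebraic. Hence all linear relations among them are defined over $\Qb$.
\end{proof}

\subsection{The period $D$}\label{ss:D}

Let $Y^j$ be a Shimura surface for $\SO(V^j)$. It maps to $C$ by $\pr_1$, so that $x\in\rho_\Q$ gives a form $x^*\eta$ on $Y^j$. For $\varphi\in\cS(V^j(\A_f)^2)$, let $\Theta^j(\varphi)$ be the theta series formed with $\Phi$ at $\sigma_j$ and with the Gaussian at $\sigma_{j'}$. We define
\[
 \theta^j=\theta^j(\varphi,x)=\int_{Y^j\times[0,1]}\Theta^j(\varphi)\wedge c_1(\cL)\wedge x^*\eta.
\]
This is a $(0,2)$-form on $X$ with values in $\omega^2$.

Let $\cX$ be the tower of Shimura varieties for $\SO(V_5)$, and let $\cL$ be the product of the tautological bundles of the two real places. The variety $X$ is a finite \'etale cover of a component of $\cX$, and $\cL$ pulls back to $\omega$. The isomorphism $\cL^3\cong\Omega^6$ is defined over $\Qb$, and a form $f$ of weight $3$ with algebraic Fourier coefficients gives the algebraic differential $(2\pi i)^6f\,d\tau$. Hence the $\Qb$-structure on $H^2(\cX,\cL^2)$ which is compatible with that of $X$ is
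\begin{equation}\label{eq:structures}
 \mathbf H=\pi^{-4}H^2(\cX_{\Qb},\cL^2),
\end{equation}
where the right hand side refers to the canonical model of $\cL$.

\begin{proposition}\label{prop:plane}
Let $\Pi_{\Qb}\subset\Pi_f$ be the span of the $\vartheta(\varphi,x)$ with $\varphi$ algebraic and $x\in\rho_\Q$.
\begin{enumerate}
\item The space $\Pi_{\Qb}$ is a $\Qb$-form of $\Pi_f$. There are equivariant injections $e_1,e_2$ of $\Pi_f$ into the harmonic $\cL^2$-valued $(0,2)$-forms on $\cX$, which induce the same $\Qb$-valued inner product on $\Pi_{\Qb}$, such that
\begin{equation}\label{eq:cj}
 \theta^j(\varphi,x)=c_j\,e_j(\vartheta(\varphi,x))|_X,\qquad |c_j|^2\sim\pi^{-11}\Omega_j^+\Omega_j^-L(E,1)L(E,2).
\end{equation}
\item The $\Pi_f$-isotypic part of $\mathbf H$ is $\Pi_{\Qb}\otimes\cN$ for a $\Qb$-structure $\cN$ on $\C^2=\C e_1\oplus\C e_2$.
\item Let $\alpha$ be a closed $(0,2)$-form of moderate growth on $X$ or $\cX$ whose class is $\Qb$-rational, in the sense of \eqref{eq:structures} in the second case. Then $(\langle\alpha,e_1(y)\rangle,\langle\alpha,e_2(y)\rangle)\in\cN$ for all $y\in\Pi_{\Qb}$.
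\end{enumerate}
\end{proposition}

Here a change of the level of $Y^j$ multiplies $c_j$ by a rational number.

\begin{proof}
(1) The only part of $\Phi$ which contributes to $\theta^j$ is
\[
 \pm\,t\,dt\sum_{a,b}(-1)^{a+b}\xi_{ab}W^+_{3-a}Z^-_{3-b}.
\]
Its coefficients are the polynomials
\begin{equation}\label{eq:harmonic}
 z_{\alpha1}w_2^+,\qquad z_{\alpha2}w_1^+,\qquad z_{\alpha1}w_1^+-z_{\alpha2}w_2^+.
\end{equation}
These are joint harmonics, of type $(1,-1)$ for $\UU(2)$ and of type $\C^2\boxtimes\C^2$ for $\OO(2)\times\OO(2)$. The latter is the type of $f_x\circ\pr_1$, and it has minimal degree in the representation of $\OO(2,2)$ that this vector generates. By Lemma \ref{lem:howe}, the form $\theta^j(\varphi,x)$ is nonzero whenever $\vartheta(\varphi,x)$ is. It comes from a vector of $\Pi^j$ of type $(1,-1)$ at $\sigma_j$ and $(2,2)$ at $\sigma_{j'}$. It is harmonic, because $\Pi^j$ has the infinitesimal character of holomorphic forms of weight $2$.

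For an algebraic invariant measure, $Y^j$ has volume $\sim\pi^2$, and $\pi c_1(\cL)$ is an algebraic invariant form. Hence the coefficients of $\pi^{-1}\theta^j$ are lifts of $f_x\circ\pr_1$ by algebraic Schwartz functions. Now (1) follows from \eqref{eq:fx} and Proposition \ref{prop:norm}, with $|c_j|^2\sim\pi^2\cdot\pi^{-1}\Omega_j^+\Omega_j^-\cdot a_4^2$.

(2) The cohomology of the canonical extension of $\cL^2$ is computed by forms of moderate growth \cite{Ha}, and even by automorphic forms \cite{Su}. By (d), its $\Pi^-_\frp$-isotypic part is a direct summand over $\Qb$, and is the space of harmonic cusp forms with this component. In particular it is semisimple, and the projector onto the $\Pi_f$-isotypic part is defined over $\Qb$. By (b), the only cuspidal representations with finite part $\Pi_f$ are $\Pi^1$ and $\Pi^2$. At one real place, the forms of degree $0,1,2$ have $K$-types $(2,2)$, $(2,0)$, $(1,-1)$. By (c), $\Pi^-$ contributes only in degree $0$, and each $\Pi^j$ contributes exactly one copy of $\Pi_f$ to $H^2$.

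(3) On $\cX$, the pairing with $e_j(y)$ factors through the projector just described, so the assertion follows from (1) and (2). On $X$, we first apply the trace map to $\cX$.
\end{proof}

\begin{definition}
We let $D$ be the absolute value of the determinant of a basis of $\cN\subset\C^2$. It is well defined up to $\sim$.
\end{definition}

\section{The construction of the extensions}

The goal of this section is the following theorem. We fix a factorizable $\Q$-valued function $\varphi$ and a morphism $x\colon C\to E$ such that $y=\vartheta(\varphi,x)\ne0$.

\begin{theorem}\label{thm:ext}
There exists $c\in\Qb^\times$ with the following property. For every $\Q$-rational linear form $\lambda$ on $H^2(X,\omega^2)$, there exists $u\in H^1_\cM$ such that
\[
 \int_{E_j}r_j(u)\wedge\eta=c\,\lambda(\theta^j)\qquad(j=1,2).
\]
\end{theorem}

\subsection{A diagram of Shimura varieties}

We take $h_a$ as in Lemma \ref{lem:basepoint} with $p_0=1$, and put
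\[
 V_I^j=V^j\oplus P^{\oplus I},\qquad\varphi_I=\varphi\otimes\bigotimes_{a\in I}\varphi_a.
\]
We choose levels $U_I\subset\SO(V^j_I)(\A_f)$ which fix $\varphi_I$, increase with $I$, and contain $\SO(\Lambda_v)^I$ for all $v\ne\frl$. We make them neat by shrinking them at $\frl$, and we take $U_\emptyset$ small enough for $x$.

By the theory of conjugation of Shimura varieties \cite[II.4, III.5]{Mi} (compare \cite[\S7]{Br}), there is a diagram of smooth projective varieties $Y_I$ over $F$ whose fibre at $\sigma_j$ is the diagram of Shimura varieties $Y_I^j$ of the groups $\SO(V_I^j)$. The bundle $\cL$ and the weighted special cycles $Z(T,\varphi_I)$ are defined over $F$, compatibly with both uniformizations. We put $Y=Y_\emptyset$, and we write $x$ also for the composite $Y\to C\to E$.

\begin{lemma}\label{lem:low}
For $I\ne\emptyset$ we have $H^1(Y_I)=H^3(Y_I)=0$, and $H^2(Y_I)$ is spanned by classes of divisors defined over $F$.
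\end{lemma}

\begin{proof}
The dimension of $Y_I$ is at least $18$, so the vanishing follows from \cite{VZ}. By \cite{BMM}, the second cohomology of a component of $Y_I^1$ is spanned by $c_1(\cL)$ and by the components of the Shimura subvarieties of the groups $\SO(b^\perp)$, with $b\in V_I^1$ totally positive. It suffices to show that these subvarieties and $Y_I$ are geometrically connected.

By the theory of elementary divisors, any vector of $\mathbb H(c)^2\otimes F_v$ can be moved into the first plane by an isometry of the lattice. Its stabilizer therefore contains reflections in vectors of norm $cu$, for every unit $u$. Hence the spinor norms of the stabilizer of $b$ in $U_I$ contain all units for $v\ne\frl$, and all of $F_v^\times$ for $v\in\Sigma$. A character of the group of components is thus a quadratic character which is unramified outside $\frl\infty$ and trivial at $\Sigma$. It is trivial by the choice of $\Sigma$.
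\end{proof}

Let $\cC$ be the total complex of Nori motives attached to
\[
 \bigoplus_{|I|=3}R\Gamma(Y_I)\to\bigoplus_{|I|=2}R\Gamma(Y_I)\to\bigoplus_{|I|=1}R\Gamma(Y_I)\to R\Gamma(Y),
\]
placed in degrees $0,\dots,3$. Its spectral sequence degenerates at $E_2$ by weights. By Lemma \ref{lem:low}, the motive $H=H^4(\cC)(2)$ has three graded pieces:
\begin{gather*}
 \mathrm{Gr}_0H=\operatorname{Ker}\Bigl(\bigoplus_{|I|=3}H^4(Y_I)\to\bigoplus_{|I|=2}H^4(Y_I)\Bigr)(2),\\
 \mathrm{Gr}_{-2}H=\text{a sum of copies of }\Q(1),\qquad \mathrm{Gr}_{-3}H=H^1(Y)(2).
\end{gather*}
Define $p\colon H^1(Y)\to H^1(E)$ by $p(\alpha)=x_*(\alpha\cup c_1(\cL))$.

\begin{lemma}\label{lem:split}
The map $p$ extends to a morphism $W_{-2}H\to H^1(E)(2)$.
\end{lemma}

\begin{proof}
A class in $\mathrm{Gr}_{-2}H$ is represented by divisors $D_a$ on the varieties $Y_{\{a\}}$, defined over $F$, such that $\sum D_a|_Y$ is homologically trivial. The corresponding extension of $\Q(1)$ by $H^1(Y)(2)$ is a twist of the $1$-motive of the point $\sum D_a|_Y\in\Pic^0(Y)(F)\otimes\Q$ (see \cite{ABV}). Its push-out by $p$ is a twist of the $1$-motive of a point of $E(F)\otimes\Q$. Since $L(E,1)\ne0$ and $\frp$ exactly divides the conductor, $E(F)$ is finite \cite[Theorem A]{Zh}. Hence the push-out of $W_{-2}H$ by $p$ is split.
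\end{proof}

Pushing out $H$ by this morphism, we obtain an extension of $\mathrm{Gr}_0H$ by $H^1(E)(2)$. Every family of codimension two cycles whose classes define an element $z\in\mathrm{Gr}_0H$ therefore gives an element $u(z)\in H^1_\cM$.

\subsection{The calculation of the regulator}

\begin{proof}[Proof of Theorem \ref{thm:ext}]
Let $\Theta_I^j$ be the theta series of $\varphi_I$ formed with $\Phi$ at $\sigma_j$ and with the Gaussian at $\sigma_{j'}$. Restriction to a smaller domain kills the forms $e_\alpha^\pm$ belonging to the removed copy of $P$. Hence the $\Theta_I^j$ form a theta family on the manifolds $Y_I^j\times[0,1]$. By Lemma \ref{lem:cocycle}(3) and the theorem of Kudla and Millson \cite{KM}, \cite{Ku}, the part of $\Theta_I^j$ of degree $0$ on $X$ has class $c_0(2\pi i)^2G_I$ in $H^4(Y_I^j,\C)$, where
\[
 G_I=\sum_{T\ge0}[Z(T,\varphi_I)]\,c_1(\cL^{-1})^{2-\operatorname{rank}T}\,e^{2\pi i\tr(T\tau)}.
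\]
Thus $G_I$ is a $\Q$-rational modular form with values in the span of the classes of cycles defined over $F$. It is the same series for $j=1$ and $j=2$.

Apply Proposition \ref{prop:division} to $\lambda$ with $k=\Q$, using the same forms $\beta_I$ for both $j$. The classes $z_I=\mu_I(G_I)$, for $|I|=3$, are classes of cycles with rational coefficients. By the cocycle property they define an element $z\in\mathrm{Gr}_0H$. We put $u=u(z)$.

Fix $j$. Let $\gamma=(\gamma_I)$ be the cocycle of Proposition \ref{prop:division}, and put $\gamma_\emptyset=\int_X\beta\wedge\Theta^j_\emptyset$. This is a closed $2$-form on $Y^j\times[0,1]$. By Lemma \ref{lem:cocycle}(2), its restrictions to $t=0$ and $t=1$ have types $(2,0)$ and $(0,2)$. They are closed and cohomologous, so both vanish.

Consequently $\gamma|_{t=0}$ and $\gamma|_{t=1}$, extended by zero on $Y^j$, are cocycles in the de Rham complex of $\cC$. By Lemma \ref{lem:cocycle}(2) they lie in $F^2$ and $\overline F^2$, respectively, and both lift $c_0z$. Integration over $[0,1]$ shows that their difference is cohomologous, up to sign, to the closed $1$-form $\alpha=\int_0^1\gamma_\emptyset$ on $Y^j$. Hence $2c_0\,r_j(u)=\pm p(\alpha)$. Finally,
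\[
 \int_{E_j}p(\alpha)\wedge\eta=\int_{Y^j}\alpha\wedge c_1(\cL)\wedge x^*\eta=\pm\int_X\beta\wedge\theta^j=\pm\lambda(\theta^j),
\]
with signs independent of $\lambda$ and $j$.
\end{proof}

\begin{corollary}\label{cor:R}
There exist $u_1,u_2\in H^1_\cM$ such that $\pi^2\,\Omega^+R(u_1,u_2)\sim|c_1c_2|/D$.
\end{corollary}

\begin{proof}
The map $\cN\to H^2(X,\omega^2)$ sending $(n_1,n_2)$ to $\sum n_je_j(y)|_X$ is injective, and its image consists of $\Qb$-rational classes. Choose $\Q$-rational forms $\lambda_1,\lambda_2$ which are independent on this image. Then $|\det(\lambda_i(e_j(y)))|\sim1/D$. Apply Theorem \ref{thm:ext} to $\lambda_1$ and $\lambda_2$, and use \eqref{eq:b} and \eqref{eq:cj}. Since $R(u_1,u_2)$ is real, no absolute value is needed on the left.
\end{proof}

\section{The theta kernel and the calculation of the period}

In this section we determine $D$ and prove the main theorem. Let $V_6=V_5\oplus\langle d\rangle$, and let $\varphi\in\cS(V_6(\A_f)^2)$ be $\Qb$-valued. We form the theta series of $\varphi$ with $\Psi_0$ at both real places, and we let $\cK=\cK(\varphi)$ be its restriction to $X\times\cX$. It is a $\db$-closed $(0,4)$-form of moderate growth with values in $\omega^2\boxtimes\cL^2$.

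\subsection{The rationality of the kernel}

The purpose of this subsection is to establish the following.

\begin{proposition}\label{prop:kernel}
If $\beta$ represents a $\Qb$-rational linear form on $H^2(X,\omega^2)$, then the class of $\int_X\beta\wedge\cK$ lies in $\pi^{-2}H^2(\cX_{\Qb},\cL^2)=\pi^2\mathbf H$.
\end{proposition}

We now take $h_a$ as in Lemma \ref{lem:basepoint} with $p_0\neq1$. Put $\cX_\emptyset=\cX$ and $\cF_\emptyset=\cL^2$. For $I\ne\emptyset$, let $\cX_I$ be the Shimura variety of $\SO(V_6\oplus P^{\oplus I})$ at a suitable level. Its signature at both places is $(n,2)$, with $n\ge20$. Put $k=2|I|$, and let $\cF_I$ be the automorphic bundle given by $\cH_k^\vee\otimes\cL^2$ at both places.

Let $\Theta_I$ be $\pi^{-2k}$ times the theta series of $\varphi\otimes\bigotimes_{a\in I}\varphi_a$ formed with $\Psi_k$ at both places, and let $\Theta_\emptyset=\cK$. The transpose of multiplication by $p_0$ is a morphism $\cF_{I\cup\{a\}}|_{\cX_I}\to\cF_I$, defined over $\Qb$. After scaling it by an algebraic number, \eqref{eq:family} holds, so that we have a theta family. Proposition \ref{prop:koecher} applies to $\cX_I$ in degrees at most $4$ when $I\neq\emptyset$.

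\begin{lemma}\label{lem:vanishing}
For $I\ne\emptyset$ and $i<4$, we have $H^i(\cX_I,\cF_I)=0$.
\end{lemma}

\begin{proof}
Let $\mathbb V$ be the local system with highest weight $(k-1,k-1,0,\dots,0)$ at both places. By Kostant's theorem, $\cF_I$ is a summand of the term of degree $4$ of the dual BGG complex of $\mathbb V$. The spectral sequence of this complex degenerates \cite{HZ}, \cite[\S2.3]{La}. So it suffices to show that $H^q(\cX_I,\mathbb V)=0$ for $q<8$.

These degrees are smaller than the codimension of the boundary. Hence $H^q(\cX_I,\mathbb V)$ is the intersection cohomology of the minimal compactification, and is computed by the discrete spectrum \cite{Lo}, \cite{BC}. Since $k\geq2$, a unitary representation of $\SO(n,2)$ has no cohomology with these coefficients below degree $4$ \cite{VZ}. There are two real places, so the assertion follows.
\end{proof}

\begin{lemma}\label{lem:cycles}
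For $I\ne\emptyset$, the class of the part of $\Theta_I$ of degree $0$ on $X$ lies in $\pi^{-2}M_{I,\Qb}\otimes H^4(\cX_{I,\Qb},\cF_I)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cocycle}(1) this class is holomorphic in $\tau$. It is therefore a modular form, and we may compute its $T$-th Fourier coefficient by taking $\operatorname{Im}\tau_j=s\cdot1_2$ and letting $s\to\infty$. We test against a compactly supported closed form on $\cX_I$.

The coefficient is a sum over the pairs of vectors $b=(b_1,b_2)$ with $T(b)=T$. At each real place, let $b_+$ and $b_-$ be the projections of $b$ to the positive and negative subspaces. The summand is a polynomial in $\sqrt s\,b_+$ times $s^{1-k}e^{-c\pi s|b_-|^2}$, with $c>0$ algebraic. Including the normalizing factor $\pi^{-k}$, its leading term is an algebraic multiple of
\begin{equation}\label{eq:leading}
 \pi\,p(b_+)\,s^2\,(b_{\alpha1}e_\alpha^-)\wedge(b_{\alpha'2}e_{\alpha'}^-)\,e^{-c\pi s|b_-|^2}.
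\end{equation}

If $b_1$ and $b_2$ are linearly dependent, the summand is zero. Indeed, its coefficients transform under $\OO(n)$ by constituents of $\cH_k\otimes\bigwedge^2\C^n$, and for $k\ge2$ these have no vector fixed by $\OO(n-1)$. If $b_1$ and $b_2$ are independent but $T$ is not totally positive definite, then at one of the places $b_-$ vanishes nowhere. On a compact set only finitely many $b$ with $T(b)=T$ have $b_-$ in a given bounded set, so the sum of these terms tends to zero.

If $T$ is totally positive definite, the summand concentrates on the special subvariety $Z_b$ of codimension $4$ defined by $b_-=0$. At each place, the two components of $b_-$ are complex normal coordinates, and their conjugate differentials are the two $1$-forms in \eqref{eq:leading}. Thus \eqref{eq:leading} contributes an algebraic multiple of $\pi$ per place, and the lower order terms tend to zero. The limit is an algebraic multiple of $\pi^2$ times the current of integration over $Z_b$ with coefficient $p\mapsto p(b)$.

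The determinant of the normal bundle of $Z_b$ is $\cL^{-2}$, and $p\mapsto p(b)$ is an invariant section of $\cF_I\otimes\cL^{-2}$ on $Z_b$. This section is defined over $\Qb$. Its Gysin image in $H^4(\cX_{I,\Qb},\cF_I)$ is represented by $(2\pi i)^4$ times the above current, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kernel}]
The complex $A_\bullet$ and the map $A_\bullet\to A(\cX)[-2]$ are the analytic counterparts of objects defined in coherent cohomology over $\Qb$. By Lemma \ref{lem:vanishing} and Proposition \ref{prop:koecher}, in both the algebraic and the analytic setting we have
\[
 H^4(A_\bullet)=\operatorname{Ker}\Bigl(\bigoplus_{|I|=3}H^4(\cX_I,\cF_I)\to\bigoplus_{|I|=2}H^4(\cX_I,\cF_I)\Bigr).
\]
A class in $H^4(A_\bullet)$ is therefore rational as soon as its components with $|I|=3$ are. Let $\gamma$ be the cocycle of Proposition \ref{prop:division}. By part (1) of that proposition and Lemma \ref{lem:cycles}, the class of $\pi^2\gamma$ is $\Qb$-rational. Hence so is its image $\pi^2\int_X\beta\wedge\cK$.
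\end{proof}

\subsection{The Saito--Kurokawa component of the kernel}

For $y,y'\in\Pi_{\Qb}$, we put
\[
 \cK_i=\langle\cK,\ve\,e_i(y')\rangle_\cX,\qquad t_{ji}=\langle\cK_i,e_j(y)\rangle_X,
\]
where $\ve$ is viewed, through the spinor norm, as a locally constant function on $\cX$. The $\cK_i$ are closed $(0,2)$-forms of moderate growth on $X$. By Propositions \ref{prop:kernel} and \ref{prop:plane}(3), the class of $(\cK_1,\cK_2)$ lies in $\pi^2H^2(X_{\Qb},\omega^2)\otimes\cN$. A second application of Proposition \ref{prop:plane}(3) gives
\begin{equation}\label{eq:t}
 (t_{ji})\in\pi^2\,\cN\otimes\cN.
\end{equation}
The form $\cK$ has total degree $2$ at each real place, and $e_i(y')$ has degree $2$ at $\sigma_i$. Hence $\cK_i$ has degree $0$ at $\sigma_i$, and $t_{11}=t_{22}=0$.

We now fix $j$ and put $i=j'$. If $\varphi=\varphi_5\otimes\varphi_d$, then $\cK_i=\xi\cdot\theta_d(\varphi_d)$. Here $\theta_d$ is the unary theta series of $\langle d\rangle$, and $\xi$ is the lift of $\ve\,\overline{e_i(y')}$ by $\Psi_0\otimes\Psi_0\otimes\varphi_5$. The components of $\xi$ belong to the theta lift $\Xi$ of $\Pi^i\otimes\ve$ to $\Mp_4$.

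\begin{lemma}\label{lem:Xi}
The representation $\Xi$ is nonzero, irreducible and cuspidal. As $\varphi_5$ and $y'$ vary, the components of $\xi$ span the space of all vectors of $\Xi$ of type $(\frac12,-\frac32)$ at $\sigma_j$ and $(\frac32,\frac32)$ at $\sigma_i$.
\end{lemma}

\begin{proof}
At each place, exactly one extension of $\Pi^i_v\otimes\ve_v$ to $\OO(V_5)=\SO(V_5)\times\{\pm1\}$ has a nonzero lift to $\Mp_4$. At a finite place, $-1$ acts on this extension by the local root number. These statements are proved in \cite{AB} and in \cite{GS}, \cite{GT2}. We first identify the extensions at the real places. Let $\chi_l$ be the representation of $\OO(2)$ with weights $\pm l$.

At $\sigma_j$ the representation is $\Pi^-$. The determinant of $\OO(3)$ does not occur in $\cP$, so the extension which lifts contains $1\boxtimes\chi_2$. This type has degree $2$, which is minimal. The corresponding part $W_1^-W_2^-$ of $\Psi_0$ consists of joint harmonics, of $\UU(2)$-type $(\frac12,-\frac32)$.

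At $\sigma_i$ the representation is $\Pi^+\otimes\mathrm{sgn}$. Since $\Pi^+$ is a lift from $\Mp_2$, its lowest $K$-type is the restriction of $\C^3\boxtimes1$. The two extensions of the twist therefore contain $\C^3\boxtimes\det$ and $\bigwedge^2\C^3\boxtimes1$, respectively. In the first extension all types have odd degree, and by (c) none has degree $1$. So $\C^3\boxtimes\det$, of degree $3$, has minimal degree. But it occurs in the joint harmonics only in genus at least $1+2$. By Lemma \ref{lem:howe}, it is the second extension which lifts. There $\bigwedge^2\C^3\boxtimes1$ has the minimal degree $2$. The corresponding part $Z_1^-Z_2^-$ of $\Psi_0$ consists of joint harmonics, of $\UU(2)$-type $(\frac32,\frac32)$.

At both real places $-1$ acts trivially, and the local root numbers are $+1$. The completed central value of $\Pi^i\otimes\ve$ is a nonzero multiple of $L(E\otimes\ve,1)L(1,\ve)L(0,\ve)$. Here we use that $\ve_\frp$ is ramified, so that the local factor at $\frp$ introduces no zero. In particular the global root number is $+1$, and the product of the local extensions is automorphic. Its lift to $\Mp_2$ vanishes, because at inert primes the Satake parameters do not contain $q_v^{\pm1/2}$. By the criterion of \cite{Ya}, nonvanishing of the local lifts and of the central value now implies that $\Xi$ is nonzero and cuspidal. It is irreducible by \cite{JS}.

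Finally, Lemma \ref{lem:howe} shows that some $\xi$ is nonzero, and that the two $\UU(2)$-types occur once in the local components of $\Xi$. The span in question is stable under $\Mp_4(\A_f)$, so the last assertion follows.
\end{proof}

\begin{lemma}\label{lem:ternary}
The representation $\Xi$ is the theta lift of an automorphic extension of $\rho^j$ to $\OO(V_3^j)$.
\end{lemma}

\begin{proof}
The discriminant character of a ternary space of determinant $d$ is $\ve$. By the unramified correspondence, the partial standard $L$-function of $\Xi$ twisted by $\ve$ is $L^S(s,\rho)\zeta_F^S(s+\frac12)\zeta_F^S(s-\frac12)$. It has a pole at $s=\frac32$. Hence $\Xi$ has a nonzero lift to $\OO(V')$ for some ternary space $V'$ of determinant $d$ \cite{KR}, \cite{Ya}. Write $V'$ as the trace zero part of $(B',d\Nrd)$.

The signatures of $V'$ are $(3,0)$ or $(1,2)$. In the Fock model for $(3,0)$, all $\UU(2)$-types have entries at least $\frac32$. In that for $(1,2)$, the second entry is at most $-\frac12$. By Lemma \ref{lem:Xi}, the algebra $B'$ is split at $\sigma_j$ and ramified at $\sigma_i$. In particular $V'$ is anisotropic. By \cite{JS}, the lift of $\Xi$ to $\OO(V')$ is irreducible, and its lift back to $\Mp_4$ is $\Xi$. It has the Satake parameters of $\rho$, so it extends the transfer of $\rho$ to $B'$. Thus $B'$ is split at the good primes of $E$.

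At a bad prime $v\ne\frp$, the spaces $V'_v$ and $V_{5,v}$ have the same discriminant character. If $V_v'$ were anisotropic, the first occurrences of $\Xi_v$ in the two Witt towers would have dimensions adding up to at most $3+5$. The conservation relation \cite{SZ} says that this sum is $12$. So $B'$ is split at $v$. By parity it is ramified at $\frp$, and $B'=B^j$.
\end{proof}

\begin{lemma}\label{lem:seesaw}
Let $f\in\rho^j$, let $\varphi_3\in\cS(V_3^j(\A)^2)$ be even, and let $f'\in\Pi^j$. Then
\[
 \langle\theta_{V_3^j}(\varphi_3,f)\,\theta_d(\varphi_d),f'\rangle=2\,\langle\theta_{V^j}(\varphi_3\otimes\varphi_d,f\circ\pr_1),f'\rangle.
\]
\end{lemma}

\begin{proof}
Let $g$ be the lift of $\overline{f'}$ to $\SO(V^j)$ by $\varphi_3\otimes\varphi_d$. The left hand side is the integral of $fg$ over $[\SO(V_3^j)]$. Automorphic representations of $\SO(V^j)$ come by restriction from pairs of representations of $(B^j)^\times$. The Satake parameters of $g$ are those of $\rho|\cdot|^{1/2}\oplus\rho|\cdot|^{-1/2}$. This forces one member of the pair to be a character and the other to be the corresponding twist of $\rho^j$. Hence $g=g_1\circ\pr_1+g_2\circ\pr_2$ with $g_1,g_2\in\rho^j$, and
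\[
 \int_{[\SO(V_3^j)]}fg=\int_{[\SO(V_3^j)]}f\,(g_1+g_2)=\int_{[\SO(V^j)]}(f\circ\pr_1+f\circ\pr_2)\,g.
\]
The main involution fixes $\varphi_3\otimes\varphi_d$ and interchanges $\pr_1$ and $\pr_2$, so the two terms on the right are equal.
\end{proof}

\begin{theorem}\label{thm:period}
We have $D^2\sim\pi^{-18}L(E,1)L(E\otimes\ve,1)$.
\end{theorem}

\begin{proof}
We apply Proposition \ref{prop:norm} three times. The case $r=5$ shows that the components of the forms $a_5^{-1}\xi$ lie in a model of $\Xi$. By Lemma \ref{lem:ternary} and the case $r=3$, this model is spanned, up to a scalar of algebraic absolute value, by the forms $a_3^{-1}\theta_{V^j_3}(\varphi_3,f)$. Here $f$ runs through a model of $\rho^j$, and $\varphi_3$ is algebraic with the local parities prescribed by the extension to $\OO(V_3^j)$. Lemma \ref{lem:seesaw} and the case $r=4$ now give
\begin{equation}\label{eq:size}
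 |t_{ji}|^2\in\frac{a_5^2\,a_4^2}{a_3^2}\,\Qb=\pi^{-14}L(E,1)L(E\otimes\ve,1)\,\Qb.
\end{equation}

We next show that $t_{ji}$ is not identically zero as a function of $(\varphi,y,y')$. Take $\varphi_3$ to be the Gaussian at $\sigma_i$. At $\sigma_j$ take it among the polynomials \eqref{eq:harmonic}, with $\alpha$ the positive direction of $V_3^j$. These have the $\UU(2)$-types of Lemma \ref{lem:Xi}. They also have the prescribed parities, since the $\UU(2)$-type of a polynomial determines its parity. By Lemmas \ref{lem:Xi} and \ref{lem:seesaw}, it suffices to find finite components, with the prescribed parities on $V^j_3$, such that $\theta_{V^j}(\varphi_3\otimes\varphi_d,f_x\circ\pr_1)\ne0$.

The archimedean factor of this lift is nonzero, as in the proof of Proposition \ref{prop:plane}(1). At a finite place $v$, parity on $V_3^j$ is the eigenvalue of the main involution. Suppose that $\vartheta_v$ vanished on one of the two eigenspaces. Then it would be equivariant for both actions $\rho_v^j\circ\pr_1$ and $\rho_v^j\circ\pr_2$ of $\GSO(V^j_v)$. These actions would then coincide, and $\rho_v^j$ would be trivial, which is not the case. This proves the claim.

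Both $t_{12}$ and $t_{21}$ are linear or antilinear in each of $\varphi,y,y'$. We may therefore choose algebraic data for which both are nonzero. Taking determinants in \eqref{eq:t}, we obtain $|t_{12}t_{21}|\sim\pi^4D^2$. The theorem follows from \eqref{eq:size}.
\end{proof}

\subsection{The regulator formula}

We can now prove our main result.

\begin{theorem}\label{thm:main}
Let $E$ be an elliptic curve over a real quadratic field, with non-split multiplicative reduction at some prime and with $L(E,1)\ne0$. Then there exist $u_1,u_2\in H^1_\cM$ and $c\in\Qb^\times$ such that the plectic regulator of $u_1\wedge u_2$ is
\[
 c\,L''(E,0)\;b_1\otimes b_2\in\Ext^2_{\Rep_\R(\cG^2)}(\R(0),H_1\boxtimes H_2).
\]
\end{theorem}

\begin{proof}
Take $u_1,u_2$ as in Corollary \ref{cor:R}. By \eqref{eq:cj}, Theorem \ref{thm:period} and Lemma \ref{lem:twist}(3),
\[
 \bigl(\pi^2\,\Omega^+R(u_1,u_2)\bigr)^2\sim\frac{\pi^{-22}\,\Omega^+\Omega^-L(E,1)^2L(E,2)^2}{\pi^{-18}L(E,1)L(E\otimes\ve,1)}\sim\pi^{-4}(\Omega^+)^2L(E,2)^2.
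\]
Hence $R(u_1,u_2)\sim\pi^{-4}L(E,2)$. By the functional equation, this is $\sim L''(E,0)$.
\end{proof}

\begin{corollary}
Let $E$ be an elliptic curve over a real quadratic field whose $j$-invariant is not an algebraic integer. Then the conclusion of Theorem \ref{thm:main} holds for infinitely many quadratic twists of $E$.
\end{corollary}

\begin{proof}
Prescribe the components of a quadratic character at the bad primes so that the twist has non-split multiplicative reduction at a prime where $j(E)$ is not integral. Changing the sign of the character at one real place changes the root number of the twist. We may therefore arrange that the root number is $+1$, and apply \cite{FH}.
\end{proof}

\begin{remark}
The hypothesis $g=2$ enters essentially in \eqref{eq:t}. Over a field of degree $g$, the kernel $\cK$ pairs the class attached to a set of real places with the class attached to the complementary set. Only for $g=2$ does it pair the classes attached to single places with one another. We do not know how to calculate $D$ when $g>2$.
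\end{remark}

\end{document}
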